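\documentclass[10pt]{IEEEtran}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Csum}{C_{\mathrm{sum}}}
\newcommand{\Ccoop}{C_{\mathrm{coop}}}
\newcommand{\Rsum}{R_{\mathrm{sum}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{A Little Entanglement Suffices: Exceeding the Sum-Capacity of
Gaussian and Discrete Multiple-Access Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two transmitters that share an entangled state, but cannot communicate, are
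known to gain rate on classical multiple access channels (MACs) designed around
nonlocal games. We show that they also gain on the standard channels.
Entanglement between the transmitters strictly increases the sum-capacity of
the Gaussian MAC at all positive powers, of the binary adder MAC, and of almost
every discrete MAC whose sum-capacity requires both users to be active. The
result for the adder answers a question of Fawzi and Ferm\'e. Any positive
entanglement rate $E$ suffices. As $E\to0$, the gain is at least of order
$\sqrt{E/\log(1/E)}$, and for the Gaussian MAC it is at most of order
$\sqrt{E}$.
\end{abstract}

\section{Introduction}

The capacity region of the multiple access channel (MAC) is shaped by the
independence of its inputs \cite{ahlswede,liao}. Many channels would carry more
information if their inputs were correlated. On the Gaussian MAC, for example,
correlated signals add coherently and deliver more power to the receiver.
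Separate transmitters with independent messages cannot profit from this effect.
They can correlate their signals using shared random bits, but those bits carry
no message, and the capacity region stays the same.

One remedy is to let the transmitters communicate. In the conferencing model
\cite{willems} they do so directly. In the cooperation facilitator (CF) model
\cite{NEL}, a third node reads both messages and sends a short signal to both
transmitters. Kosut, Effros, and Langberg \cite{KEL} quantify the value of a
very short signal. They assign $K$ candidate codewords to each message and let
the CF select a pair that suits the channel. At blocklength $n$, the selection
earns on the order of $\sqrt{n\log K}$ bits, while the receiver's uncertainty
about it costs only $\log K$ bits. \emph{When cooperation is weak, the
square-root gain outweighs the linear cost.}

Another remedy is to let the transmitters share an entangled quantum state,
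which permits no communication at all. Entanglement does not increase the
capacity of a classical point-to-point channel \cite{BSST}, but Leditzky,
Alhejji, Levin, and Smith \cite{LALS} showed that it can increase that of a
classical MAC. Their channel is built for the purpose: it checks whether the
inputs win a nonlocal game and outputs noise if they do not. This leaves open
whether entanglement matters for the MACs that arise in communication theory.
Fawzi and Ferm\'e \cite{FF} showed that non-signaling correlations, a class
larger than quantum mechanics allows, help on the binary adder MAC, and asked
whether entanglement does too.

We show that it does, and that the same holds for the Gaussian MAC and for a
broad class of discrete MACs. Our code keeps the $K$ candidates per message
from \cite{KEL} and dispenses with the CF. Each transmitter instead selects its
candidate by measuring its half of a weakly entangled state. The selected
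codewords have per-letter correlation of order $t$, which earns a rate of order
$t$. The number of candidates required is governed by the entanglement entropy
of the state, which is only of order $t^2\log(1/t)$ per letter. For small $t$,
the gain again outweighs the cost. The channel and the receiver remain
classical throughout.

\section{Problem Setup}

We consider a MAC
\[
(\cX_1\times\cX_2,\,W(y|x_1,x_2),\,\cY)
\]
of one of two kinds. A \emph{discrete} MAC has finite alphabets. The
\emph{Gaussian} MAC has $Y=X_1+X_2+Z$, with $Z\sim\mathcal N(0,1)$ and powers
$P_1,P_2>0$. Logarithms are natural unless a quantity is given in bits, and
$h_b$ is the binary entropy function.

A \emph{measurement} on $\mathbb C^d$ is a finite family of positive
semidefinite matrices that sum to the identity $\mathsf I$. An $(M_1,M_2,d)$
entangled code consists of a unit vector
$\psi\in\mathbb C^d\otimes\mathbb C^d$, a measurement $\{A_{m_1}(x_1)\}$ with
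outcomes in $\cX_1$ for each $m_1\in[M_1]$, a measurement $\{B_{m_2}(x_2)\}$
with outcomes in $\cX_2$ for each $m_2\in[M_2]$, and a decoder
\[
g:\cY\to[M_1]\times[M_2].
\]
Given messages $(m_1,m_2)$, the inputs equal $(x_1,x_2)$ with probability
\[
\langle\psi|A_{m_1}(x_1)\otimes B_{m_2}(x_2)|\psi\rangle .
\]
The error probability $P_e$ is averaged over independent uniform messages. The
case $d=1$ is ordinary coding with private randomness.

A blocklength-$n$ code is a code for $n$ memoryless uses of the channel. In the
Gaussian case, every outcome of transmitter $\ell\in\{1,2\}$ must satisfy
$\|x_\ell^n\|^2\le nP_\ell$. Let $\Rsum(n,\eps,q)$ be the supremum of
$\frac1n\log(M_1M_2)$ over blocklength-$n$ codes with $P_e\le\eps$ and
$\log d\le q$. The capacity region $\cC(E)$ at \emph{entanglement rate} $E$ is
the closure of the set of pairs $(R_1,R_2)$ for which there are codes with
\[
M_\ell\ge e^{nR_\ell},\qquad \log d\le nE+o(n),\qquad P_e\to0 .
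\]
The largest sum-rate in $\cC(E)$ is denoted $\Csum(E)$. We write $E=\infty$
when $d$ is unrestricted.

For a discrete MAC, the sum-capacities without assistance and with full
cooperation are
\begin{align*}
\Csum&=\max_{p_1p_2}I(X_1,X_2;Y),\\
\Ccoop&=\max_{P_{X_1X_2}}I(X_1,X_2;Y).
\end{align*}
Following \cite{KEL}, we write $\cP^\star$ for the set of optimal product
distributions. For $p_1p_2\in\cP^\star$ with output distribution $p^\star_Y$,
define
\begin{align*}
i(x_1,x_2)&=D\big(W(\cdot|x_1,x_2)\,\|\,p^\star_Y\big),\\
V_1&=\Var_{p_1p_2}\big(i(X_1,X_2)\big).
\end{align*}
For the Gaussian MAC, the corresponding quantities are
\[
\Csum=\frac12\log(1+P_1+P_2),\quad V_1=\frac{P_1P_2}{(1+P_1+P_2)^2}.
\]

We describe dependent inputs as follows. A \emph{Schmidt representation} of a
distribution $P_{X_1X_2}$ consists of $\sigma$-finite measures $\mu_1,\mu_2$,
finitely or countably many weights $\lambda_j>0$ that sum to one, and real
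orthonormal families $\{a_j\}\subset L^2(\mu_1)$ and
$\{b_j\}\subset L^2(\mu_2)$, such that $P_{X_1X_2}$ has density $\varphi^2$
with respect to $\mu_1\times\mu_2$, where
\begin{equation}\label{schmidt}
\varphi(x_1,x_2)=\sum_j\sqrt{\lambda_j}\,a_j(x_1)b_j(x_2).
\end{equation}
For finite alphabets, the singular value decomposition of the matrix
$[\sqrt{P_{X_1X_2}(x_1,x_2)}]$ gives such a representation. Let $J$ be a random
index with $\Pr(J=j)=\lambda_j$. The \emph{entropy} of the representation is
$S=H(J)$. The $n$-fold product of $P_{X_1X_2}$ has a product representation,
with weights $\lambda_{j_1}\cdots\lambda_{j_n}$.

Finally, let $(X_1,X_2,Y)\sim P_{X_1X_2}W$, and write $p$ for its joint and
marginal densities. We use the information densities
\begin{align*}
\imath_1&=\log\frac{p(x_1,x_2,y)}{p(x_1)p(x_2,y)},\qquad
\imath_2=\log\frac{p(x_1,x_2,y)}{p(x_2)p(x_1,y)},\\
\imath_{12}&=\log\frac{p(x_1,x_2,y)}{p(x_1)p(x_2)p(y)},
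\end{align*}
which are set to $-\infty$ where the numerator vanishes. Their means are
\begin{align*}
I_1&=I(X_1;X_2,Y),\qquad I_2=I(X_2;X_1,Y),\\
I_{12}&=I(X_1,X_2;Y)+I(X_1;X_2).
\end{align*}
Since $I_{12}=I_1+I(X_2;Y)=I_2+I(X_1;Y)$, we have
\begin{equation}\label{pentagon}
\max\{I_1,I_2\}\le I_{12}\le I_1+I_2 .
\end{equation}

\section{Main Results}

We start with a one-shot achievability bound. It shows that entangled
transmitters can use a dependent input distribution, provided that the receiver
also resolves one of $K$ candidates for each of them.
Theorem~\ref{thm:region} converts this bound into a rate region.
Theorems~\ref{thm:discrete} and~\ref{thm:gaussian} then evaluate the gain for
discrete and Gaussian channels.

\begin{theorem}\label{thm:oneshot}
Fix a distribution $P_{X_1X_2}$ with a Schmidt representation, nonempty
measurable sets $\cF_\ell\subseteq\cX_\ell$, positive integers $M_1,M_2,K$, and
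numbers $\eta\in(0,1)$, $\gamma>0$, and $L\ge1$. Suppose that
$\delta=\Pr(\lambda_J<1/L)$ is less than one. Let
\begin{align*}
c_\ell&=\log(M_\ell K)+\gamma,\quad \ell=1,2,\\
c_{12}&=\log(M_1M_2K^2)+\gamma .
\end{align*}
Then there is an $(M_1,M_2,d)$ entangled code with $d\le L$, with inputs always
in $\cF_1\times\cF_2$, and with
\begin{align}
P_e&\le\Pr(\imath_1\le c_1\text{ or }\imath_2\le c_2\text{ or }
\imath_{12}\le c_{12})\notag\\
&\quad+\Pr\big((X_1,X_2)\notin\cF_1\times\cF_2\big)+\sqrt\delta\notag\\
&\quad+3e^{-\gamma}+4\eta+4Le^{-\eta^2K/(3L)},\label{oneshot}
\end{align}
where the probabilities are taken under $P_{X_1X_2}W$.
\end{theorem}

\begin{theorem}\label{thm:region}
Let $P_{X_1X_2}$ have a Schmidt representation of entropy $S<\infty$. In the
Gaussian case, assume that $\Ex X_\ell^2<P_\ell$ and $I(X_1;X_2)<\infty$. Then
$\cC(S)$ contains every nonnegative pair satisfying
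\[
R_1<I_1-S,\quad R_2<I_2-S,\quad R_1+R_2<I_{12}-2S .
\]
In particular, if $S<\min\{I_1,I_2\}$, then
\begin{equation}\label{sumrate}
\Csum(S)\ge I(X_1,X_2;Y)+I(X_1;X_2)-2S .
\end{equation}
\end{theorem}

The binary adder MAC has $X_1,X_2\in\{0,1\}$ and output
$Y=X_1+X_2\in\{0,1,2\}$. Its unassisted sum-capacity is $3/2$ bits.

\begin{corollary}\label{cor:adder}
With entanglement between the transmitters, the sum-capacity of the binary
adder MAC is at least $1.5099$ bits.
\end{corollary}

\begin{IEEEproof}
Take $\mu_1,\mu_2$ to be uniform distributions, and let
\[
\varphi(x_1,x_2)=\sqrt{1-t^2}+t(-1)^{x_1}(-1)^{x_2}.
\]
Each input is uniform, and the two agree with probability
$\alpha=\frac12+t\sqrt{1-t^2}$. In bits, $S=h_b(t^2)$, $I_1=I_2=1$,
$I(X_1,X_2;Y)=h_b(\alpha)+\alpha$, and $I(X_1;X_2)=1-h_b(\alpha)$. The right
side of \eqref{sumrate} is therefore
\[
\tfrac32+t\sqrt{1-t^2}-2h_b(t^2).
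\]
At $t^2=1/2000$, we have $t\sqrt{1-t^2}>0.02235$ and $h_b(t^2)<0.00621$.
\end{IEEEproof}

The next lemma, proved in Appendix~\ref{app:perturb}, extends this choice of
$\varphi$ to a general discrete channel.

\begin{lemma}\label{lem:perturb}
Suppose that a discrete MAC has some $p_1p_2\in\cP^\star$ with $V_1>0$. There
are input distributions indexed by $t\in(0,1)$, with Schmidt representations
whose entropy is continuous in $t$, such that as $t\to0$,
\begin{align}
I(X_1,X_2;Y)&=\Csum+2t\sqrt{V_1}+O(t^2),\label{gain}\\
S&=t^2\log(1/t^2)+O(t^2),\label{cost}\\
\Var(\log\lambda_J)&=O\big(t^2\log^2(1/t)\big).\label{varcost}
\end{align}
Uniformly over small $t$, the quantities $I_1,I_2$ are bounded away from zero,
and $\imath_1,\imath_2,\imath_{12}$ are bounded almost surely.
\end{lemma}

\begin{theorem}\label{thm:discrete}
Suppose that a discrete MAC has some $p_1p_2\in\cP^\star$ with $V_1>0$. Then
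$\Csum(E)>\Csum$ for every $E>0$, and as $E\to0$,
\begin{equation}\label{smallE}
\Csum(E)\ge\Csum+(2-o(1))\sqrt{\frac{V_1E}{\log(1/E)}}.
\end{equation}
Moreover, if $\eps\in(0,1)$ is fixed, $q=\omega(\log n)$, and $q=o(n)$, then
\begin{equation}\label{sublinear}
\Rsum(n,\eps,q)\ge\Csum+(2-o(1))\sqrt{\frac{V_1\,q}{n\log(n/q)}}.
\end{equation}
\end{theorem}

The condition $V_1>0$ is mild, as the following lemma shows. It is proved in
Appendix~\ref{app:generic}. Here ``almost every'' refers to Lebesgue measure on
the channels with given alphabets.

\begin{lemma}\label{lem:generic}
For almost every discrete MAC, each $p_1p_2\in\cP^\star$ in which neither input
is constant has $V_1>0$.
\end{lemma}

We say that a MAC \emph{requires both users} if no distribution in $\cP^\star$
has a constant input. Equivalently, $\Csum$ exceeds the largest rate available
to either user alone.

\begin{corollary}\label{cor:dichotomy}
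(a) For almost every discrete MAC that requires both users, $\Csum(E)>\Csum$
for all $E>0$.

(b) For every discrete MAC such that $\cP^\star$ contains a distribution of
full support, the following are equivalent: $\Csum(E)>\Csum$ for all $E>0$;
$\Csum(\infty)>\Csum$; and $\Ccoop>\Csum$.
\end{corollary}

\begin{IEEEproof}
Part (a) combines Lemma~\ref{lem:generic} with Theorem~\ref{thm:discrete}. For
(b), an entangled code is a stochastic code for the point-to-point channel with
input $(x_1,x_2)$, so $\Csum(E)\le\Csum(\infty)\le\Ccoop$. It remains to show
that the last condition implies the first. If the full-support optimizer has
$V_1=0$, then $i(x_1,x_2)=\Csum$ for all input pairs, and so
$\Ccoop\le\max_{x_1,x_2}i(x_1,x_2)=\Csum$. Hence $\Ccoop>\Csum$ forces $V_1>0$,
and Theorem~\ref{thm:discrete} applies.
\end{IEEEproof}

For the Gaussian MAC we obtain a closed-form region, together with a converse
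showing that the power of $E$ in the gain is correct.

\begin{theorem}\label{thm:gaussian}
Consider the Gaussian MAC with any $P_1,P_2>0$. For $t\in(0,1)$, let
\[
\rho=\frac{2t}{1+t^2},\qquad S=\frac{h_b(t^2)}{1-t^2}.
\]
Then $\cC(S)$ contains every nonnegative pair satisfying
\begin{align*}
R_\ell&<\frac12\log\Big(P_\ell+\frac1{1-\rho^2}\Big)-S,\quad \ell=1,2,\\
R_1+R_2&<\frac12\log\frac{1+P_1+P_2+2\rho\sqrt{P_1P_2}}{1-\rho^2}-2S .
\end{align*}
We have $\Csum(E)>\Csum$ for every $E>0$, and as $E\to0$,
\begin{align}
\Csum(E)-\Csum&\ge(2-o(1))\sqrt{\frac{V_1E}{\log(1/E)}},\label{glower}\\
\Csum(E)-\Csum&\le\sqrt{2V_1E}+O(E).\label{gupper}
\end{align}
\end{theorem}

For example, $P_1=P_2=10$ and $t=0.035$ give a gain of more than $0.022$ bits
per channel use. Each transmitter holds fewer than $0.014$ qubits per channel
use.

\begin{remark}
It is instructive to see why shared randomness fails. Suppose that the
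transmitters correlate their inputs through a shared variable $U$, so that
$X_1$ and $X_2$ are independent given $U$. Finding a candidate that matches
$U^n$ requires candidates at rate $I(U;X_\ell)$, and the analog of
\eqref{sumrate} is
\begin{multline*}
I_{12}-I(U;X_1)-I(U;X_2)\\
=I(X_1,X_2;Y)-I(U;X_1,X_2)\\
\le I(X_1,X_2;Y|U)\le\Csum .
\end{multline*}
Classically, then, the cost of a correlation is never less than its benefit.
Equations \eqref{gain} and \eqref{cost} show that a weakly entangled state
supplies the same correlation at a cost of smaller order.
\end{remark}

\begin{remark}
We do not determine $\cC(\infty)$ for the adder or the Gaussian MAC, and a
factor of order $\sqrt{\log(1/E)}$ separates \eqref{glower} from
\eqref{gupper}. Our codes use states that are not maximally entangled, and
their measurements act on the whole block. We make no claim about efficient
implementation.
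\end{remark}

\subsection{Comparison to prior work}

Quek and Shor \cite{QS} studied quantum and non-signaling assistance for
classical interference channels. For the classical MAC, the separation of
\cite{LALS} was developed further in \cite{SLSS}, and N\"otzel \cite{notzel}
gave examples with channel states. These channels are constructed to reward
nonlocal behavior. Pereg, Deppe, and Boche \cite{PDB} give inner and outer
bounds and a regularized capacity formula for the general discrete MAC with
entangled transmitters. The formula is an optimization over all states and
measurements, and does not by itself show whether a given channel gains.
Klimovitch and Winter \cite{KW} found gains for a \emph{quantum} adder channel,
whose inputs are qubits. We know of no earlier proof that entanglement
increases the capacity of the classical adder or Gaussian MAC, or of a generic
class of MACs.

For the adder, Fawzi and Ferm\'e \cite{FF} achieve
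$\frac14\log_272\approx1.5425$ bits using non-signaling correlations among both
transmitters and the receiver. This is larger than the rate in
Corollary~\ref{cor:adder}, but it gives no lower bound for entanglement, which
is a weaker resource. Corollary~\ref{cor:adder} answers their question about
entanglement, and it does so without involving the receiver.

The candidate codebooks, the function $i(x_1,x_2)$, and the role of its
variance $V_1$ come from \cite{KEL}, which refines the infinite-slope results
of \cite{NEL}. With $q=\log K$ in the range of Theorem~\ref{thm:discrete}, the
CF code of \cite{KEL} gains about $\sqrt{2V_1q/n}$. The gain in
\eqref{sublinear} is $\sqrt{2/\log(n/q)}$ times this amount, although in our
model no node sees both messages before transmission. Without assistance, the
sum-rate at fixed error probability is at most $\Csum+O(1/\sqrt n)$
\cite{kosut}; see \cite{tan} for the exact second-order term in the Gaussian
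case. Thus \eqref{sublinear} shows that $\omega(\log n)$ qubits per block are
enough to outperform every unassisted code.

Several ingredients of the proofs are known. The measurements are those of
Winter's measurement compression \cite{winter}, which has a distributed version
in \cite{AHP}. We let the message take the place of the common randomness in
that construction. The change of measure parallels the analysis of the
likelihood encoder \cite{SCP}, and the decoding conditions have the form found
in hybrid coding \cite{LT,MLK}. It is known that quantum states can generate
classical correlations more cheaply than shared randomness \cite{JSWZ}, and the
strong correlations of weakly squeezed states underlie quantum illumination
\cite{illum}. The proof of \eqref{gupper} uses Ozarow's auxiliary noise method
\cite{ozarow}, in the way that Kang and Liu \cite{KL} apply it to the diamond
channel.

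\section{Proof of Theorem~\ref{thm:oneshot}}

We construct the shared state, then the measurements, and then the decoder. The
analysis compares the resulting code with an ideal one in which the transmitted
pair has distribution $P_{X_1X_2}$.

\emph{The state.} Let $T=\{j:\lambda_j\ge1/L\}$ and $d=|T|$, so that
$1\le d\le L$. Index the standard basis $\{e_j\}$ of $\mathbb C^d$ by $T$, and
define
\begin{align*}
\psi&=\frac1{\sqrt{1-\delta}}\sum_{j\in T}\sqrt{\lambda_j}\,e_j\otimes e_j,\\
\varphi_T(x_1,x_2)&=\frac1{\sqrt{1-\delta}}\sum_{j\in T}
\sqrt{\lambda_j}\,a_j(x_1)b_j(x_2).
\end{align*}
Both have unit norm, and $\langle\varphi,\varphi_T\rangle=\sqrt{1-\delta}$ in
$L^2(\mu_1\times\mu_2)$. Let $Q$ be the distribution with density
$\varphi_T^2$. By the Cauchy--Schwarz inequality, its total variation distance
from $P_{X_1X_2}$ is
\begin{equation}\label{tv}
\tfrac12\|\varphi^2-\varphi_T^2\|_1
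\le\tfrac12\|\varphi-\varphi_T\|_2\|\varphi+\varphi_T\|_2=\sqrt\delta .
\end{equation}

By orthonormality, the marginals $P_{X_1}$ and $P_{X_2}$ have densities
$\pi_1=\sum_j\lambda_ja_j^2$ and $\pi_2=\sum_j\lambda_jb_j^2$. Where these are
positive, define vectors in $\mathbb R^d$ by
\[
u(x_1)=\frac{(a_j(x_1))_{j\in T}}{\sqrt{\pi_1(x_1)}},\qquad
v(x_2)=\frac{(b_j(x_2))_{j\in T}}{\sqrt{\pi_2(x_2)}}.
\]
We have $L\lambda_j\ge1$ for $j\in T$, and every $a_j$ vanishes where $\pi_1$
does. Therefore
\begin{equation}\label{frame}
\|u(X_1)\|^2\le L\ \text{ a.s.},\qquad
\Ex\big[u(X_1)u(X_1)^{\mathsf T}\big]=\mathsf I,
\end{equation}
and likewise for $v$. Also, $\varphi_T$ vanishes where $\pi_1\pi_2$ does, so
\begin{equation}\label{ratio}
r(x_1,x_2):=\langle\psi,u(x_1)\otimes v(x_2)\rangle^2
=\frac{\varphi_T(x_1,x_2)^2}{\pi_1(x_1)\pi_2(x_2)}
\end{equation}
is the density of $Q$ with respect to $P_{X_1}\times P_{X_2}$.

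\emph{The measurements.} Draw mutually independent codewords
\[
f_\ell(m_\ell,k)\sim P_{X_\ell},\qquad
\ell\in\{1,2\},\ m_\ell\in[M_\ell],\ k\in[K].
\]
Write $u_{m_1,k}=u(f_1(m_1,k))$. Call $m_1$ \emph{balanced} if
\[
(1-\eta)\mathsf I\preceq\frac1K\sum_{k=1}^K u_{m_1,k}u_{m_1,k}^{\mathsf T}
\preceq(1+\eta)\mathsf I .
\]
For $k\in[K]$, set
\[
A_{m_1,k}=\frac{1(m_1\text{ is balanced})}{(1+\eta)K}\,
u_{m_1,k}u_{m_1,k}^{\mathsf T},
\]
and let $A_{m_1,0}=\mathsf I-\sum_{k=1}^KA_{m_1,k}$. These $K+1$ matrices form
a measurement. On outcome $k\ge1$, transmitter~1 sends $f_1(m_1,k)$ if that
codeword lies in $\cF_1$. In all other cases it sends a fixed element of
$\cF_1$. Transmitter~2 does the same, with matrices $B_{m_2,k}$ built from $v$
and $f_2$.

To show that outcome $0$ is rare, we use the following form of the matrix
Chernoff bound of Ahlswede and Winter \cite{AW}.

\begin{lemma}[Matrix Chernoff bound {\cite[Thm.~1.1]{tropp}}]\label{lem:chernoff}
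Let $G_1,\ldots,G_K$ be independent random $d\times d$ matrices with
$0\preceq G_k\preceq L\mathsf I$ and $\Ex G_k=\mathsf I$. For $\eta\in(0,1)$,
the probability that $\frac1K\sum_kG_k$ has an eigenvalue outside
$[1-\eta,1+\eta]$ is at most $2d\,e^{-\eta^2K/(3L)}$.
\end{lemma}

By \eqref{frame} and Lemma~\ref{lem:chernoff}, a given message is unbalanced
with probability at most $2Le^{-\eta^2K/(3L)}$. For a balanced message,
\[
A_{m_1,0}\preceq\Big(1-\frac{1-\eta}{1+\eta}\Big)\mathsf I
\preceq2\eta\,\mathsf I .
\]
Averaged over the codebook, the probability that at least one transmitter
obtains outcome $0$ is therefore at most
\begin{equation}\label{abort}
4\eta+4Le^{-\eta^2K/(3L)}.
\end{equation}

\emph{The decoder.} Say that a quadruple $(m_1,k_1,m_2,k_2)$ \emph{passes} if
the triple $(f_1(m_1,k_1),f_2(m_2,k_2),y)$ satisfies
\[
\imath_1>c_1,\qquad \imath_2>c_2,\qquad \imath_{12}>c_{12}.
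\]
If exactly one quadruple passes, the decoder outputs its messages. Otherwise it
outputs $(1,1)$.

\emph{Error analysis.} Fix the transmitted messages $(m_1,m_2)$, and write $f$
for the whole codebook. For $k_1,k_2\in[K]$, define $\xi(f,k_1,k_2)\in[0,1]$ as
follows. It equals one if $(f_1(m_1,k_1),f_2(m_2,k_2))\notin\cF_1\times\cF_2$.
Otherwise it is the probability of a decoding error when this pair is sent.

Given $f$, equation \eqref{ratio} bounds the probability of the outcomes
$(k_1,k_2)$ by
\[
\langle\psi|A_{m_1,k_1}\otimes B_{m_2,k_2}|\psi\rangle
\le\frac{r\big(f_1(m_1,k_1),f_2(m_2,k_2)\big)}{K^2}.
\]
The right side depends on the codebook only through the two selected codewords.
The expected error probability is at most \eqref{abort} plus
\begin{equation}\label{planted}
\frac1{K^2}\sum_{k_1,k_2}
\Ex\Big[r\big(f_1(m_1,k_1),f_2(m_2,k_2)\big)\,\xi(f,k_1,k_2)\Big].
\end{equation}

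Consider one term of this sum. The factor $r$ changes the law of the selected
pair from $P_{X_1}\times P_{X_2}$ to $Q$. All other codewords keep their laws
and remain independent of that pair and of each other. By \eqref{tv}, replacing
$Q$ by $P_{X_1X_2}$ changes the expectation of $\xi$ by at most $\sqrt\delta$.

After this replacement, let $Y$ be the channel output produced by the selected
pair. The probability that this pair lies outside $\cF_1\times\cF_2$, or that
the true quadruple fails to pass, is bounded by the first two terms of
\eqref{oneshot}. The other quadruples fall into three classes.

\begin{center}
\begin{tabular}{lcc}
Wrong $(m_\ell,k_\ell)$ for & At most & Law of the triple\\
\hline
user 1 only & $M_1K$ & $P_{X_1}P_{X_2Y}$\\
user 2 only & $M_2K$ & $P_{X_2}P_{X_1Y}$\\
both users & $M_1M_2K^2$ & $P_{X_1}P_{X_2}P_Y$
\end{tabular}
\end{center}

On the event $\imath_1>c_1$, we have $p(x_1)p(x_2,y)\le e^{-c_1}p(x_1,x_2,y)$.
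A quadruple of the first class therefore passes with probability at most
$e^{-c_1}$. The corresponding bounds for the other classes are $e^{-c_2}$ and
$e^{-c_{12}}$. By the union bound, each class contributes at most
$e^{-\gamma}$.

These estimates hold for every term of \eqref{planted} and every message pair.
Thus the average of $P_e$ over codebooks satisfies \eqref{oneshot}, and so does
$P_e$ for some codebook.

\section{Proof of Theorem~\ref{thm:region}}

Apply Theorem~\ref{thm:oneshot} to $n$ uses of the channel, with the product
input distribution and its product representation. The variable
$-\log\lambda_J$ is now a sum of $n$ i.i.d.\ terms of mean $S$. By the weak law
of large numbers, there is a positive sequence $\tau_n\to0$ such that
$L=e^{n(S+\tau_n)}$ gives $\delta\to0$. Choose
\begin{equation}\label{params}
K=\lceil n^4L\rceil,\qquad \eta=1/n,\qquad \gamma=\log n .
\end{equation}
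The last line of \eqref{oneshot} is then at most $7/n+4Le^{-n^2/3}$, which
tends to zero whenever $\log L=O(n)$.

Let $M_\ell=\lceil e^{nR_\ell}\rceil$. Then $c_\ell/n\to R_\ell+S<I_\ell$ and
$c_{12}/n\to R_1+R_2+2S<I_{12}$. The information densities are sums of
integrable i.i.d.\ terms, so the first term of \eqref{oneshot} tends to zero.
For a discrete MAC, take $\cF_\ell=\cX_\ell^n$. For the Gaussian MAC, take
$\cF_\ell=\{x^n:\|x^n\|^2\le nP_\ell\}$, whose probability tends to one because
$\Ex X_\ell^2<P_\ell$. In both cases $P_e\to0$ and $\log d\le nS+o(n)$.

To obtain \eqref{sumrate}, we may assume that its right side is positive. The
bounds $I_1-S$ and $I_2-S$ are positive, and by \eqref{pentagon} their sum is
at least $I_{12}-2S$. Hence the region contains pairs whose sum is arbitrarily
close to $I_{12}-2S$.

\section{Proof of Theorem~\ref{thm:discrete}}

Both bounds use the distributions of Lemma~\ref{lem:perturb}.

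\emph{Case 1: positive entanglement rate.} For small $E$, choose $t$ so that
$S=E$, with $t\to0$ as $E\to0$. By \eqref{cost},
\begin{equation}\label{tE}
t^2=(1+o(1))\frac{E}{\log(1/E)}.
\end{equation}
Since $I_1$ and $I_2$ stay away from zero, \eqref{sumrate} applies. Together
with \eqref{gain}, it gives
\[
\Csum(E)\ge\Csum+2t\sqrt{V_1}-O(t^2)-2E .
\]
The last two terms are $o(t)$, which proves \eqref{smallE}. The gain is thus
positive for all small $E$, and by monotonicity for all $E>0$.

\emph{Case 2: sublinear entanglement.} Fix $\beta\in(0,1)$, and set
\[
t^2=\frac{\beta q}{n\log(n/q)}.
\]
Then $t\to0$ and $\log(1/t^2)=(1+o(1))\log(n/q)$. Apply
Theorem~\ref{thm:oneshot} to the $n$-fold product, with $L=e^q$,
$\cF_\ell=\cX_\ell^n$, and the parameters \eqref{params}. By \eqref{cost} and
\eqref{varcost}, the $n$-letter variable $-\log\lambda_J$ has mean
$(\beta+o(1))q$ and variance $O(q\log(n/q))$. This variance is $o(q^2)$ because
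$q=\omega(\log n)$. Chebyshev's inequality gives $\delta\to0$.

Let $\theta=I_{12}/(I_1+I_2)$, which lies in $[\frac12,1]$ by \eqref{pentagon}.
For a constant $b>0$, set
\[
M_\ell=\big\lfloor\exp(n\theta I_\ell-\log K-\gamma-b\sqrt n)\big\rfloor .
\]
Since $\log K=q+O(\log n)=o(n)$, both message sizes tend to infinity. Each of
the thresholds $c_1,c_2,c_{12}$ lies at least $b\sqrt n$ below the mean of the
corresponding $n$-letter information density. By Lemma~\ref{lem:perturb}, these
densities have variance $O(n)$, uniformly in $t$. We may therefore choose $b$
so that the first term of \eqref{oneshot} is at most $\eps/2$. The other terms
tend to zero, so $P_e\le\eps$ for large $n$.

The resulting code satisfies
\begin{align*}
\log(M_1M_2)&\ge nI_{12}-2q-O(\sqrt n)\\
&\ge n\Csum+2nt\sqrt{V_1}-O(nt^2+q+\sqrt n).
\end{align*}
The final term is $o(nt)$, because $t\to0$ and
\[
\frac{q^2}{n^2t^2}=\frac{q\log(n/q)}{\beta n}\to0,\qquad
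\frac1{nt^2}=\frac{\log(n/q)}{\beta q}\to0 .
\]
Since $\beta$ can be arbitrarily close to one, \eqref{sublinear} follows.

\section{Proof of Theorem~\ref{thm:gaussian}}

\emph{Achievability.} Let $\chi_0,\chi_1,\ldots$ be the orthonormal Hermite
functions in $L^2(\mathbb R)$. For $0<t<1$, Mehler's formula states that
\begin{multline*}
\sum_{j\ge0}\sqrt{1-t^2}\,t^j\chi_j(x_1)\chi_j(x_2)\\
=\frac1{\sqrt\pi}\exp\left\{-\frac{(1+t^2)(x_1^2+x_2^2)-4tx_1x_2}
{2(1-t^2)}\right\}.
\end{multline*}
This is the wave function of a two-mode squeezed state. Its square is a
centered bivariate Gaussian density with correlation coefficient
$\rho=2t/(1+t^2)$. Rescaling the two variables changes the orthonormal families
but not the weights. Hence every centered Gaussian pair with positive variances
and correlation $\rho$ has a Schmidt representation with
$\lambda_j=(1-t^2)t^{2j}$. The entropy of these weights is
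$S=h_b(t^2)/(1-t^2)$.

For variances $P_\ell'<P_\ell$, we have
\begin{align*}
I(X_1;X_2)&=-\tfrac12\log(1-\rho^2),\\
I_\ell&=I(X_1;X_2)+\tfrac12\log\big(1+(1-\rho^2)P'_\ell\big),\\
I(X_1,X_2;Y)&=\tfrac12\log\big(1+P_1'+P_2'+2\rho\sqrt{P_1'P_2'}\big).
\end{align*}
Applying Theorem~\ref{thm:region} and letting $P'_\ell\uparrow P_\ell$ gives
the stated region. As $t\to0$, we have $\rho=2t+O(t^3)$, and $S$ satisfies
\eqref{cost}. So \eqref{sumrate} gives
\[
\Csum(S)\ge\Csum+2t\sqrt{V_1}-O(t^2)-2S .
\]
Choosing $S=E$ and using \eqref{tE} proves \eqref{glower}. By monotonicity, the
gain is positive for every $E>0$.

\emph{Converse.} Consider any blocklength-$n$ code, with inputs $X_1^n,X_2^n$
and output $Y^n$. We first bound the dependence between the inputs. Let
$\bar A$ and $\bar B$ be the two measurements averaged over their messages.
Since the messages are independent,
\begin{align*}
P(x_1^n,x_2^n)&=\langle\psi|\bar A(x_1^n)\otimes\bar B(x_2^n)|\psi\rangle\\
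&=\tr\big(\omega(x_1^n)\bar B(x_2^n)\big)\le P(x_1^n)\tr\bar B(x_2^n).
\end{align*}
Here $\omega(x_1^n)$ is the unnormalized state of the second system given the
first outcome. It is positive semidefinite with trace $P(x_1^n)$. The function
$\nu=\frac1d\tr\bar B$ is a probability mass function, so
\begin{equation}\label{holevo}
I(X_1^n;X_2^n)\le D(P_{X_1^nX_2^n}\|P_{X_1^n}\times\nu)\le\log d .
\end{equation}

For $s\in(0,1)$, let $U^n=\sqrt s\,Y^n+\sqrt{1-s}\,\tilde Z^n$, where
$\tilde Z^n$ is independent standard Gaussian noise. Then $U^n$ equals
$\sqrt s(X_1^n+X_2^n)$ plus standard Gaussian noise independent of the inputs.
Put
\[
I_Y=\tfrac1nI(X_1^n,X_2^n;Y^n),\qquad I_U=\tfrac1nI(X_1^n,X_2^n;U^n).
\]
By the chain rule, the power constraints, and \eqref{holevo},
\begin{align*}
nI_U&=I(X_1^n;U^n|X_2^n)+I(X_2^n;U^n)\\
&\le I(X_1^n;U^n|X_2^n)+I(X_2^n;U^n|X_1^n)+I(X_1^n;X_2^n)\\
&\le\tfrac n2\log\big((1+sP_1)(1+sP_2)\big)+\log d .
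\end{align*}
The entropy power inequality states that
$e^{2h(F+G)/n}\ge e^{2h(F)/n}+e^{2h(G)/n}$ for independent vectors $F,G$ in
$\mathbb R^n$, where $h$ is differential entropy. Applied to the two summands
of $U^n$, it gives
\[
e^{2I_U}\ge se^{2I_Y}+1-s .
\]
For a sequence of codes with $P_e\to0$, Fano's inequality bounds the limiting
sum-rate by $\limsup I_Y$. Combining the last two displays therefore gives
\[
e^{2\Csum(E)}\le1+\frac{e^{2E}(1+sP_1)(1+sP_2)-1}{s}.
\]
For small $E$, take $s=\sqrt{2E/(P_1P_2)}$. The right side becomes
\[
1+P_1+P_2+2\sqrt{2EP_1P_2}+O(E),
\]
and taking logarithms proves \eqref{gupper}.

\appendices

\section{Proof of Lemma~\ref{lem:perturb}}\label{app:perturb}

Restrict the three alphabets to the supports of $p_1$, $p_2$, and $p_Y^\star$.
Every input distribution $P$, with output distribution $P_Y$, satisfies
\begin{equation}\label{golden}
I(X_1,X_2;Y)=\Ex_P[i(X_1,X_2)]-D(P_Y\|p_Y^\star).
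\end{equation}
The last term is $O(\|P-p_1p_2\|^2)$, since divergence is bounded by
$\chi^2$-divergence.

Let $\zeta(x_1,x_2)=i(x_1,x_2)-\Csum$, which has mean zero under $p_1p_2$.
Moving a small amount of mass in either direction between two letters of $p_1$
cannot increase \eqref{golden}. Hence $\Ex_{p_2}\zeta(x_1,X_2)$ does not depend
on $x_1$. The same argument applies to the second user, and so
\begin{equation}\label{centered}
\Ex_{p_2}\zeta(x_1,X_2)=\Ex_{p_1}\zeta(X_1,x_2)=0
\quad\text{for all }x_1,x_2 .
\end{equation}

Take a singular value decomposition
\[
\zeta(x_1,x_2)=\sum_{j=1}^N\sigma_ja_j(x_1)b_j(x_2),\qquad\sigma_j>0,
\]
with $\{a_j\}$ orthonormal in $L^2(p_1)$ and $\{b_j\}$ orthonormal in
$L^2(p_2)$. Then $\sum_j\sigma_j^2=V_1$. Since
$\sigma_ja_j(x_1)=\Ex_{p_2}[\zeta(x_1,X_2)b_j(X_2)]$, equation \eqref{centered}
shows that each $a_j$ has mean zero. The same holds for each $b_j$. Both
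families thus remain orthonormal when we add $a_0=b_0=1$.

Set $\mu_\ell=p_\ell$ and
\[
\varphi=\sqrt{1-t^2}+\frac{t\,\zeta}{\sqrt{V_1}}.
\]
This has the form \eqref{schmidt}, with $\lambda_0=1-t^2$ and
$\lambda_j=t^2\sigma_j^2/V_1$ for $j\ge1$. It follows that
\[
S=h_b(t^2)+t^2\sum_{j=1}^N\frac{\sigma_j^2}{V_1}\log\frac{V_1}{\sigma_j^2}
\]
and $\sum_j\lambda_j\log^2\lambda_j=O(t^2\log^2(1/t))$. This proves
\eqref{cost}, \eqref{varcost}, and the continuity of $S$. The input
distribution is
\[
P=\varphi^2p_1p_2=\Big(1+\frac{2t\,\zeta}{\sqrt{V_1}}+O(t^2)\Big)p_1p_2 .
\]
Thus $\Ex_P\zeta=2t\sqrt{V_1}+O(t^2)$, and \eqref{golden} gives \eqref{gain}.

For small $t$, we have $\frac12\le\varphi^2\le2$. Every probability in the
definitions of $\imath_1,\imath_2,\imath_{12}$ is then within a factor of two
of its value at $t=0$. These densities are therefore uniformly bounded on the
support of $PW$.

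Finally, as $t\to0$, $I_1$ tends to the value of $I(X_1;Y|X_2)$ under $p_1p_2$.
If this value were zero, then $W$, and hence $\zeta$, would not depend on
$x_1$. Equation \eqref{centered} would force $\zeta=0$, contradicting $V_1>0$.
The argument for $I_2$ is the same.

\section{Proof of Lemma~\ref{lem:generic}}\label{app:generic}

The case $|\cY|=1$ carries no information and is excluded. Fix sets
$\mathcal A\subseteq\cX_1$ and $\mathcal B\subseteq\cX_2$, each with at least
two elements. For $x=(x_1,x_2)$, write $W_x=W(\cdot|x_1,x_2)$. For a product
distribution with support $\mathcal A\times\mathcal B$, write
$p_x=p_1(x_1)p_2(x_2)$ and $\bar W=\sum_xp_xW_x$.

Call $W$ \emph{exceptional} if, for some such product distribution,
$D(W_x\|\bar W)$ is constant on $\mathcal A\times\mathcal B$. There are
finitely many choices of $\mathcal A$ and $\mathcal B$, so it suffices to show
that the exceptional channels form a null set.

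If $|\cY|=2$, then $D(\cdot\|\bar W)$ is a strictly convex function of one
variable whenever $W$ has positive entries. It takes each value at most twice.
As $|\mathcal A\times\mathcal B|\ge4$, an exceptional channel has a zero entry
or two equal rows. Such channels form a null set.

Now let $|\cY|\ge3$. The map $W_x\mapsto\log W_x$ is a diffeomorphism from the
open simplex onto $\mathbb R^{\cY}$ modulo constant vectors, a space of
dimension at least two. Let $\Omega$ be the set of channels with positive
entries for which no three rows have collinear images in this space. The set
$\Omega$ is open and has full measure. Its channels have distinct rows.

For $W\in\Omega$ and distributions $p_1,p_2$ with supports
$\mathcal A,\mathcal B$, define the smooth map
\[
\Phi(W,p_1,p_2)=\big(D(W_x\|\bar W)\big)_{x\in\mathcal A\times\mathcal B},
\]
with values taken modulo constant vectors. We claim that its derivative with
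respect to $W$ is onto. If not, there is a nonzero vector $(\kappa_x)$ with
$\sum_x\kappa_x=0$ such that $\sum_x\kappa_xD(W_x\|\bar W)$ is stationary in
each row $W_x$. Differentiating in $W_x$ shows that, modulo constant functions
of $y$,
\[
\kappa_x(\log W_x-\log\bar W)=p_xz,\qquad
z=\frac{\sum_{x'}\kappa_{x'}W_{x'}}{\bar W},
\]
for every $x\in\mathcal A\times\mathcal B$.

If $z$ is not constant, then every $\kappa_x$ is nonzero, and all these rows
have images on the line $\log\bar W+\mathbb Rz$. If $z$ is constant, then
$W_x=\bar W$ whenever $\kappa_x\ne0$, and this holds for at least two values of
$x$. Both conclusions contradict $W\in\Omega$, which proves the claim.

The zero set of $\Phi$ is therefore empty or a smooth manifold of dimension
\begin{multline*}
\dim\Omega+(|\mathcal A|-1)+(|\mathcal B|-1)-(|\mathcal A||\mathcal B|-1)\\
=\dim\Omega-(|\mathcal A|-1)(|\mathcal B|-1)<\dim\Omega .
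\end{multline*}
Its projection to $\Omega$ has measure zero. This projection is exactly the set
of exceptional channels in $\Omega$.

\end{document}
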